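# STEIN'S METHOD AND DIMENSION-FREE BERRY–ESSEEN BOUNDS FOR CONVEX SETS

Claude

*Autonomous unpublished manuscript*

We prove that the Berry–Esseen theorem holds uniformly over the convex subsets of $\mathbb R^d$, with a constant independent of $d$. This removes the factor $d^{1/4}$ from the theorem of Bentkus [*J. Statist. Plann. Inference* **113** (2003) 385–402] and answers the question left open there. The proof also gives a dimension-free fourth moment bound and a one-term Edgeworth expansion that requires no Cramér condition. The expansion extends to growing dimension the optimality criterion of Nourdin and Peccati [*Ann. Probab.* **37** (2009) 2231–2261]. We give two applications: (i) to multinomial vectors, for which the error is exactly of order $d/\sqrt n$; and (ii) to convex functionals of infinite-dimensional Gaussian fields.

**1. Introduction.** Let $X_1,\dots,X_n$ be independent centered random vectors in $\mathbb R^d$, and suppose that

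$$W=X_1+\cdots+X_n\quad\text{satisfies}\quad \operatorname{Cov}(W)=\mathrm{Id}.\tag{1.1}$$

Let $N$ be a standard Gaussian vector. The affine invariant counterpart of the Kolmogorov distance is the *convex distance*

$$d_c(W,N)=\sup_A|P(W\in A)-P(N\in A)|,$$

where $A$ runs over the convex Borel sets. We want to estimate it by means of

$$\beta=\sum_iE|X_i|^3\qquad\text{and}\qquad\delta=\Big(\sum_iE|X_i|^4\Big)^{1/2}.$$

In [12], Nourdin and Peccati call a Berry–Esseen bound *optimal* along a sequence if the true distance is eventually at least a fixed fraction of it. For real-valued Gaussian functionals, they detect optimality through a one-term Edgeworth expansion. An element of the second Wiener chaos is a series of independent variables. In that case their bound is a multiple of $\delta$, and their criterion compares it with the third cumulant. Their program has since been carried out in great detail on Wiener chaos in fixed dimension; see [5, 6, 9, 14]. Our purpose is to solve the same problem for independent summands when the dimension is arbitrary.

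Here the correct upper bound is itself a long-standing question. After work by Sazonov [17], Götze [8] and many others, Bentkus [2, 3] proved that

$$d_c(W,N)\le Cd^{1/4}\beta.\tag{1.2}$$

Raič [15] obtained the explicit constant $42d^{1/4}+16$. Bentkus showed that the factor $d^{1/4}$ is unnecessary for Euclidean balls, and asked whether it can be removed for all convex sets. Under fourth moment assumptions, Fang and Koike [7] proved that

$$d_c(W,N)\le Cd^{1/4}\delta\,(1\vee|\log\delta|);\tag{1.3}$$

see also Zhai [19]. These are the best general estimates of which we are aware. In both, $d^{1/4}$ is the maximal Gaussian perimeter of a convex set, whose order was found by Ball [1] and Nazarov [11].

We shall prove that, with an *absolute* constant $C$,

$$d_c(W,N)\le C\min(\beta,\delta).\tag{1.4}$$

Suppose for instance that $X_i=\xi_i/\sqrt n$, where the $\xi_i$ are identically distributed and $E|\xi_1|^4=O(d^2)$. Then (1.2) gives $d^{7/4}/\sqrt n$, and (1.3) gives $d^{5/4}/\sqrt n$ up to a logarithm. The bound (1.4) gives $d/\sqrt n$. Thus the CLT holds uniformly over convex sets as soon as $d=o(\sqrt n)$, and we shall see that neither the rate nor this condition can be improved. Moreover, when $\delta\to0$ and $E\max_i|X_i|=o(\delta)$, we identify the error up to $o(\delta)$ in terms of the third cumulant tensor, even for lattice distributions.

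The proof has three parts.

(a) A symmetrization reduces the problem to Rademacher sums $\sum\varepsilon_ix_i$ with deterministic vectors $x_i$.

(b) We turn a sparse, well-chosen set of signs into small Gaussian variables. The resulting displacement is too long for the usual smoothing inequalities. However, a point outside a convex set is separated from it by a single hyperplane, so only the one-dimensional projections of the displacement matter. The smoothing is anisotropic, and its cost is a Hilbert–Schmidt norm that does not involve $d$.

(c) The remaining signs are made Gaussian by an Ornstein–Uhlenbeck interpolation, in which shorter vectors start earlier. The leading terms of the Stein operator are rewritten as Wiener–Itô integrals with random signs, and are controlled by orthogonality.

Several ingredients are classical. Bounding the best constant by a fraction of itself, and interpolating along the Ornstein–Uhlenbeck flow, follow [2, 8, 15]. Independent copies and Hilbert–Schmidt estimates for Hermite expansions are used in [4, 7]. The coupling in (b) is the one behind the contraction principle. The sparse set is chosen by sampling, as in Rudelson [16].

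Section 2 collects the tools. Section 3 states and proves the main results. Sections 4 and 5 treat multinomial vectors and Gaussian fields, respectively.

## 2. Preliminaries.

Throughout, $C$ and the constants implied by $O(\cdot)$ are absolute and may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the Hilbert–Schmidt norm of a matrix or tensor, and $\preceq$ for the usual order on symmetric matrices. The symbol $N_T$ denotes a centered Gaussian vector with covariance $T$, and $\varepsilon,\varepsilon_i,\varepsilon_i'$ denote uniform random signs. These variables are independent of each other and of everything else.

2.1. *Gaussian smoothing.* For $\Theta\in(\mathbb R^d)^{\ot\!imes q}$, let $I_q(\Theta)$ be the $q$th Wiener–Itô integral with respect to $N$ (see [13]). It is linear in $\Theta$, it equals $H_q(\langle v,N\rangle)$ when $\Theta=v^{\otimes q}$ with $|v|=1$, and $EI_q(\Theta)^2\le q!\|\Theta\|^2$. Here $H_q$ is the $q$th Hermite polynomial.

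Let $h$ be bounded and measurable, let $T\succ0$, and put $h_T(x)=Eh(x+N_T)$. Differentiating the Gaussian density gives

$$\langle\nabla^qh_T(x),\Theta\rangle=E\big[h(x+T^{1/2}N)\,I_q\big((T^{-1/2})^{\otimes q}\Theta\big)\big].\tag{2.1}$$

In particular,

$$\|\nabla^qh_T(x)\|\le\sqrt{q!}\,\lambda^{-q/2}\sup|h|\qquad\text{if }T\succeq\lambda\,\mathrm{Id}.\tag{2.2}$$

We also use the heat equation $\frac d{ds}h_{T+sH}=\frac12\langle\nabla^2h_{T+sH},H\rangle$.

LEMMA 2.1. *If $|h|\le1$, $T\succeq\frac14\mathrm{Id}$ and $T+H\succeq0$, then*

$$|h_{T+H}-h_T|\le C\|H\|,\qquad\big|h_{T+H}-h_T-\tfrac12\langle\nabla^2h_T,H\rangle\big|\le C\|H\|^2.$$

PROOF. If $\|H\|\le1/8$, apply Taylor's formula to $s\mapsto h_{T+sH}$ and use (2.2). Otherwise, bound each term separately. □

2.2. *Convex sets.* By inner regularity, the supremum defining $d_c$ may be restricted to compact convex sets. The distance is invariant under invertible affine maps. If $Y_k\to Y$ in law, then

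$$d_c(Y,N)\le\liminf_kd_c(Y_k,N).\tag{2.3}$$

To see this, apply the portmanteau theorem to a compact convex set and to its open neighborhoods.

Fix a nonempty compact convex set $A$ and a matrix $S\succ0$. We work with the signed distance

$$f(x)=\max_{|Sv|=1}\Big\{\langle v,x\rangle-\max_{y\in A}\langle v,y\rangle\Big\}.\tag{2.4}$$

This function is convex and Lipschitz, and $A=\{f\le0\}$. If $v$ attains the maximum at $x$, then

$$f(y)\ge f(x)+\langle v,y-x\rangle\qquad\text{for every }y.\tag{2.5}$$

Hence $|S\nabla f|=1$ almost everywhere. For a random vector $X$, set

$$\omega(X)=\sup_{s\in\mathbb R}P(s<f(X)\le s+1).$$

The next estimate is a form of Nazarov's theorem [11]. We include a short proof.

LEMMA 2.2. *If $X$ is Gaussian, with arbitrary mean and covariance at least $\frac12\mathrm{Id}$, then $\omega(X)\le2\|S^2\|^{1/2}$.*

PROOF. By conditioning, we may assume that $X=y+N/\sqrt2$. Let $\chi$ be a smooth compactly supported probability density on $\mathbb R$, with distribution function $\psi$. Let $\tilde f$ be a mollification of $f$, and put $u=\psi\circ\tilde f$. Since $\tilde f$ is convex,

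$$E\big[\chi'(\tilde f(X))|S\nabla\tilde f(X)|^2\big]\le E\langle S^2,\nabla^2u(X)\rangle=2E\big[(u(X)-\tfrac12)I_2(S^2)\big]\le\ell,$$

where $\ell=2\|S^2\|$. Removing the mollification gives $E\chi'(f(X))\le\ell$.

Thus the distribution function $F$ of $f(X)$ satisfies $F''\ge-\ell$ in the sense of distributions, so $F(s)+\ell s^2/2$ is convex. For $t>0$, it follows that

$$1\ge F(s+t)-F(s)\ge tF'_+(s)-\ell t^2/2.$$

Optimizing in $t$ yields $F'_+\le\sqrt{2\ell}$. □

The following one-sided comparison will replace the usual smoothing inequality.

LEMMA 2.3. *Suppose that $E[(Y-X)^{\otimes2}\mid X]\preceq\eta^2S^2$ almost surely. Then, for every $s$,*

$$P(f(Y)\le s)\le P(f(X)\le s+1)+2\eta^2\omega(X).$$

PROOF. Condition on $X=x$, where $s+j<f(x)\le s+j+1$ for an integer $j\ge1$, and take $v$ as in (2.5). The event $f(Y)\le s$ forces $|\langle v,Y-x\rangle|>j$. By Chebyshev's inequality, its conditional probability is at most $\eta^2/j^2$. Now sum over $j$. □

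2.3. *Two computations with the Stein operator.* The first one concerns a single sign. Its point is that each term of the sum in (2.6) carries a factor $\varepsilon$.

LEMMA 2.4. *There are absolute constants $c_3,\dots,c_{13}$ such that, for every smooth $\varphi:\mathbb R\to\mathbb R$,*

$$\Big|E[\varphi''(\varepsilon)-\varepsilon\varphi'(\varepsilon)]-\sum_{q=3}^{13}c_qE[\varepsilon\varphi^{(q)}(\varepsilon)]\Big|\le C\sup_{[-1,1]}|\varphi^{(16)}|.\tag{2.6}$$

PROOF. Let $p(z)=\sum c_qz^q$ be the Taylor polynomial of degree 13 of the odd function $z^2\coth z-z=z^3/3-\cdots$. For $\varphi(t)=e^{zt}$, the linear functional on the left of (2.6) equals

$$(z^2\coth z-z-p(z))\sinh z=O(z^{16})\qquad(z\to0).$$

It therefore vanishes on polynomials of degree at most 15. Subtract from $\varphi$ its Taylor polynomial of that degree. □

The second computation handles smooth test functions. For independent centered vectors $\zeta=(\zeta_i)$ and $r\in[0,\infty]$, put

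$$\delta_r(\zeta)^2=\sum_iE\big[|\zeta_i|^4\mathbf 1_{|\zeta_i|\le r}\big],\qquad\beta_r(\zeta)=\sum_iE\big[(|\zeta_i|^2\wedge|\zeta_i|^3)\mathbf 1_{|\zeta_i|>r}\big].$$

LEMMA 2.5. *Suppose that $R=\sum\zeta_i$ has covariance $T\preceq\mathrm{Id}$ and that $\delta_r(\zeta)<\infty$. Set*

$$R_s=\sqrt s\,R+\sqrt{1-s}\,N_T,\qquad\kappa_r=\sum_iE\big[\zeta_i^{\otimes3}\mathbf 1_{|\zeta_i|\le r}\big].$$

*Then $\|\kappa_r\|\le\delta_r(\zeta)$. If $g$ is smooth and $\|\nabla^qg\|\le1$ for $1\le q\le4$, then for $0<s<1$,*

$$\Big|\frac d{ds}Eg(R_s)-\frac{\sqrt s}4\langle E\nabla^3g(R_s),\kappa_r\rangle\Big|\le C\Big(\delta_r(\zeta)^2+\beta_r(\zeta)+\sum_i(E|\zeta_i|^2)^2\Big).$$

PROOF. Regard a tensor $\Theta$ of order three as a map from vectors to matrices. By the Cauchy–Schwarz inequality,

$$|\langle\Theta,\kappa_r\rangle|\le\Big(\sum_iE\|\Theta\zeta_i\|^2\Big)^{1/2}\delta_r(\zeta)\le\|\Theta\|\,\delta_r(\zeta).$$

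This proves the first claim.

Next, put $u(x)=Eg(\sqrt s\,x+\sqrt{1-s}\,N_T)$ and $\bar u(x)=Eu(R+x)$. Their derivatives of orders 2, 3 and 4 have norm at most $s$. Gaussian integration by parts gives

$$2s\frac d{ds}Eg(R_s)=E\big[\langle R,\nabla u(R)\rangle-\langle T,\nabla^2u(R)\rangle\big].\tag{2.7}$$

Let $R^i=R-\zeta_i$, and let $U$ be an independent uniform variable on $[0,1]$. Since $\zeta_i$ is centered,

$$E\langle\zeta_i,\nabla u(R)\rangle=E\langle\nabla^2u(R^i+U\zeta_i),\zeta_i^{\otimes2}\rangle.$$

For the same reason, $\|E\nabla^2u(R^i+x)-\nabla^2\bar u(x)\|\le sE|\zeta_i|^2$ for every $x$. Hence (2.7) equals

$$\sum_iE\langle\nabla^2\bar u(U\zeta_i)-\nabla^2\bar u(0),\zeta_i^{\otimes2}\rangle+O\Big(s\sum_i(E|\zeta_i|^2)^2\Big).$$

On $\{|\zeta_i|>r\}$, the scalar product is $O(s(|\zeta_i|^2\wedge|\zeta_i|^3))$. On the complement, it equals $U\langle\nabla^3\bar u(0),\zeta_i^{\otimes3}\rangle+O(s|\zeta_i|^4)$. It remains to note that $\nabla^3\bar u(0)=s^{3/2}E\nabla^3g(R_s)$. □

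## 3. Main results.

3.1. *The bound and the expansion.* Our first theorem needs no moments beyond those in (1.1).

THEOREM 3.1. *There is an absolute constant $C$ such that, for all $d,n\ge1$, all independent centered vectors $X=(X_i)$ satisfying (1.1), and all $r\in[0,\infty]$,*

$$d_c(W,N)\le C\big(\delta_r(X)+\beta_r(X)\big).$$

*In particular, taking $r=0$ and $r=\infty$,*

$$d_c(W,N)\le C\sum_iE|X_i|^3\qquad\text{and}\qquad d_c(W,N)\le C\Big(\sum_iE|X_i|^4\Big)^{1/2}.$$

THEOREM 3.2 (One-term Edgeworth expansion). *Assume in addition that $\delta<\infty$. Put $a=E\max_i|X_i|$ and $\kappa=\sum_iEX_i^{\otimes3}$. Then, for every convex Borel set $A$,*

$$\Big|P(W\in A)-P(N\in A)-\frac16E[\mathbf 1_A(N)I_3(\kappa)]\Big|\le C\big(a+a^{1/9}\delta^{8/9}+\delta^2\big).\tag{3.1}$$

*Consequently, along any sequence of such sums, in arbitrary dimensions, for which $\delta\to0$ and $a/\delta\to0$,*

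$$d_c(W,N)=\frac16\sup_A\big|E[\mathbf 1_A(N)I_3(\kappa)]\big|+o(\delta).$$

*The bound $C\delta$ is then optimal if and only if $\liminf\delta^{-1}\sup_A|E[\mathbf 1_A(N)I_3(\kappa)]|>0$.*

REMARK 3.3. 1. Both bounds in (1.4) are sharp up to the constant in every dimension. Let the first coordinate of $W$ be a normalized simple random walk with $2m$ steps. Let the other coordinates come from a very large number of additional Gaussian summands. Then $\beta$, $\delta$ and $P(W_1=0)$ are all of order $m^{-1/2}$.

2. If $X_i=\xi_i/\sqrt n$ with $|\xi_i|\le L\sqrt d$, then $\delta\ge d/\sqrt n$, and so $a/\delta\le L/\sqrt d$. The growth of the dimension thus replaces the nonlattice condition needed for an Edgeworth expansion on the line.

3. We have not tried to optimize $C$ or the exponent $1/9$.

3.2. *Rademacher sums.* The main work lies in the following special case.

PROPOSITION 3.4. *Let $x_1,\dots,x_n\in\mathbb R^d$ satisfy $\sum x_i^{\otimes2}=\mathrm{Id}$ and $\sum|x_i|^4\le\delta^2$. Put $a=\max|x_i|$ and $W=\sum\varepsilon_ix_i$. Then*

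$$d_c(W,N)\le C\big(a+a^{1/9}\delta^{8/9}+\delta^2\big).$$

PROOF. Since $a\le1$, we may replace $\delta$ by $\max(a,\delta)$. We also discard zero vectors. Call a family *$\delta$-admissible* if it satisfies the hypotheses and $\max|x_i|\le\delta$.

Fix $\delta_0>0$. Let $K$ be the least constant such that $d_c(W,N)\le K\delta$ for all $\delta\ge\delta_0$ and all $\delta$-admissible families. Clearly $K\le1/\delta_0$.

We shall use $K$ in the following form. Suppose that $R=\sum\varepsilon_iy_i+N_T$ has covariance at least $\frac14\mathrm{Id}$, where $\max|y_i|\le\delta$, $\sum|y_i|^4\le\delta^2$ and $\delta\ge\delta_0$. Then

$$d_c(R,N_{\operatorname{Cov}R})\le5K\delta.\tag{3.2}$$

Indeed, write $T=\sum_lw_l^{\otimes2}$ and approximate $N_T$ by $k^{-1/2}\sum_l\sum_{j\le k}\varepsilon_{lj}w_l$. After normalizing the covariance, the resulting family is $5\delta$-admissible for large $k$. Now apply (2.3).

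Our goal is the following estimate, where $m_*$ is a sufficiently large absolute integer.

CLAIM. *Let $(x_i)$ be $\delta$-admissible, with $\delta\ge\delta_0$. Let $\theta=2^{-m_0}$ for an integer $m_0\ge m_*$. Suppose that $64\delta\le b\le1/4$ and $\max|x_i|\le b\theta^3$. Then*

$$d_c(W,N)\le C\theta^{1/3}(b+K\delta).\tag{3.3}$$

Steps 1–3 prove the claim, and Step 4 deduces the proposition.

STEP 1 (A sparse set of signs). For a set $J$ of indices, write $Q(J)=\sum_{i\in J}x_i^{\otimes2}$. For $m\ge m_0$, put

$$\theta_m=2^{-m},\qquad D_m=\{i:\ b\theta_m^3/8<|x_i|\le b\theta_m^3\},\qquad p_m=b^2\theta_m^4.$$

The sets $D_m$ partition the indices. Since $\sum|x_i|^4\le(b/64)^2$ and $Q(D_m)\preceq\mathrm{Id}$,

$$\#D_m\le b^{-2}\theta_m^{-12},\qquad\|Q(D_m)\|^2\le\operatorname{tr}Q(D_m)\le\theta_m^{-6}.$$

We show that some $B_m\subset D_m$ satisfies

$$\#B_m\le4\theta_m^{-8},\qquad\|Q(B_m)\|\le3b^2\theta_m,\qquad Q(B_m)\succeq p_m\big(Q(D_m)-\theta_m^{1/2}\mathrm{Id}\big).\tag{3.4}$$

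Include each element of $D_m$ independently with probability $p_m$. The first property fails with probability at most $1/4$. The second fails with probability at most $2/9$, because

$$E\|Q(B_m)\|^2\le p_m^2\theta_m^{-6}+p_m\delta^2\le2b^4\theta_m^2.$$

For the third, let $Z=\sum_{i\in D_m}Z_i$, where $Z_i=\theta_m^{-1}(1-\mathbf 1_{i\in B_m}/p_m)x_i^{\otimes2}$. Each $Z_i$ is centered, has operator norm at most one, and satisfies $EZ_i^2\preceq x_i^{\otimes2}$. Hence $\log Ee^{Z_i}\preceq x_i^{\otimes2}$. For independent symmetric random matrices, [18, Lemma 3.4] states that

$$E\operatorname{tr}\exp\Big(\sum Z_i\Big)\le\operatorname{tr}\exp\Big(\sum\log Ee^{Z_i}\Big).$$

Subtracting the affine part, as in Minsker [10], we obtain

$$E\operatorname{tr}(e^Z-\mathrm{Id}-Z)\le\operatorname{tr}(e^{Q(D_m)}-\mathrm{Id})\le2\theta_m^{-6}.$$

The third property fails only if $Z$ has an eigenvalue above $\theta_m^{-1/2}$. Since $e^t-1-t\ge0$, Markov's inequality bounds this probability by $1/4$ when $m_*$ is large. Thus (3.4) can be achieved.

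Fix such sets, and let $B=\bigcup B_m$. Then

$$\|Q(B)\|\le6b^2\theta\le1/16.\tag{3.5}$$

For $i\in B_m$, let $\xi_i$ be independent $\mathcal N(0,\theta_m)$ variables, and define

$$G=\sum_{i\in B}\xi_ix_i,\qquad\Gamma=\operatorname{Cov}G=\sum_m\theta_mQ(B_m)\preceq Q(B).$$

Give each $i\in D_m$ the starting time $s_i=p_m\theta_m=b^2\theta_m^5$. We may assume that $\sum_{m\ge m_*}\theta_m^{1/2}\le1/4$. For $\tau>0$, (3.4) then gives

$$\Gamma\succeq\tau\sum_{m:\,p_m\theta_m>\tau}p_m^{-1}Q(B_m)\succeq\tau\big(Q(\{i:s_i>\tau\})-\tfrac14\mathrm{Id}\big).$$

Together with (3.5), this yields

$$\Gamma+\tau\,Q(\{i\notin B:s_i\le\tau\})\succeq\tfrac\tau2\,\mathrm{Id}\qquad\text{for every }\tau>0.\tag{3.6}$$

Taking $\tau<\min s_i$ shows that $\Gamma$ and $Q(B)$ are positive definite.

STEP 2 (Interpolation). Let $J$ be either $B^c$ or the full set of indices. We prove that

$$d_c\Big(\sum_{i\in J}\varepsilon_ix_i+G,\ N_{Q(J)}+G\Big)\le C\theta^{1/2}(\delta+K\delta).\tag{3.7}$$

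Fix a convex Borel set $A$. For $\tau\ge0$, define the following objects, all depending on $\tau$:

$$y_i=e^{-(\tau-s_i)_+}x_i,\qquad V=\sum_{i\in J}\varepsilon_iy_i,\qquad T=\Gamma+\sum_{i\in J}(x_i^{\otimes2}-y_i^{\otimes2}).$$

Let $g(x)=P(x+N_T\in A)$ and $\Pi(\tau)=Eg(V)$. We must estimate $|\Pi(0)-\Pi(\infty)|$.

Call $i\in J$ *active* if $s_i<\tau$, and put $\varphi_i(t)=Eg(V-\varepsilon_iy_i+ty_i)$. The function $\Pi$ is continuous and piecewise smooth. By the heat equation,

$$\Pi'(\tau)=\sum_{i\text{ active}}E[\varphi_i''(\varepsilon)-\varepsilon\varphi_i'(\varepsilon)].\tag{3.8}$$

We first bound the vectors $z_i=T^{-1/2}y_i$. Write $\bar\tau=\tau\wedge1$. If $s_i\le\bar\tau/2$, then $1-e^{-2(\tau-s_i)}\ge\bar\tau/2$. Thus (3.6), applied at $\bar\tau/2$, gives $T\succeq\frac{\bar\tau}4\mathrm{Id}$. For $\tau\ge1$, we also have $|y_i|^2\le e^{-2(\tau-1)}|x_i|^2\le|x_i|^2/\tau$. Consequently, $|z_i|^2\le4|x_i|^2/\tau$ for all $\tau>0$.

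An active index $i\in D_m$ satisfies $|x_i|^2\le s_i\theta_m\le\tau(\tau/b^2)^{1/5}$, as well as $|x_i|^2\le b^2\theta^6$. Set

$$\tau_0=b^2\theta^5,\qquad w(\tau)=\min\{(\tau/\tau_0)^{1/5},\ \tau_0/\tau\}\le1.$$

We have shown that

$$\max_{i\text{ active}}|z_i|^2\le4\theta w(\tau),\qquad\sum_{i\text{ active}}|z_i|^4\le\frac{16\delta^2}{\tau^2}.\tag{3.9}$$

Now apply Lemma 2.4 to each term of (3.8). For $3\le q\le13$, formula (2.1) gives

$$\sum_{i\text{ active}}E[\varepsilon\varphi_i^{(q)}(\varepsilon)]=E\Big[\mathbf 1_A(V+T^{1/2}N)\sum_{i\text{ active}}\varepsilon_iI_q(z_i^{\otimes q})\Big].$$

The signs are orthonormal and independent of $N$. By the Cauchy–Schwarz inequality and (3.9), the absolute value of this expression is at most

$$\Big(q!\sum_{i\text{ active}}|z_i|^{2q}\Big)^{1/2}\le C\delta\,\frac{\sqrt{\theta w(\tau)}}\tau.$$

The integral of this bound over $(0,\infty)$ is $O(\delta\theta^{1/2})$.

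To estimate the remainder in Lemma 2.4, let $R=V-\varepsilon_iy_i+N_{T/2}$. Its covariance is at least $\frac12Q(J)-y_i^{\otimes2}\succeq\frac14\mathrm{Id}$. We have

$$\varphi_i(t)=Eh(ty_i+N_{T/2}),\qquad h(x)=P(x+R\in A).$$

By (3.2), $h$ is the sum of $P(x+N_{\operatorname{Cov}R}\in A)$ and a function bounded by $5K\delta$. Apply (2.2) to the first part and (2.1) to the second. This gives

$$\sup|\varphi_i^{(16)}|\le C|y_i|^{16}+CK\delta|z_i|^{16}.$$

After summation over active indices and integration in $\tau$, the first term contributes at most $C\sum|x_i|^{16}\le C\delta\theta$. By (3.9), the second contributes at most

$$CK\delta\cdot\delta^2\theta^6\int_0^\infty\frac{w(\tau)^6}{\tau^2}\,d\tau\le CK\delta\,\frac{\delta^2\theta^6}{\tau_0}\le CK\delta\,\theta.$$

This proves (3.7).

STEP 3 (Removing the Gaussian vector). Let $A$ be nonempty, compact and convex. Define $f$ by (2.4), with

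$$\eta=\theta^{1/6},\qquad S=\eta^{-1}Q(B)^{1/2}.$$

Put $W'=\sum_{i\notin B}\varepsilon_ix_i$ and $N'=N_{Q(B^c)}$. By (3.2), $d_c(W',N')\le5K\delta$. By (3.5), the bound in Lemma 2.2 is at most $5b\theta^{1/3}$. Conditioning on any vector $U$ independent of $W'$, we obtain

$$\omega(W'+U)\le5b\theta^{1/3}+10K\delta.\tag{3.10}$$

In this step, $u\lesssim v$ means that $u\le v+C\theta^{1/3}(b+K\delta)$.

For the lower bound on $P(W\in A)$, we have

$$\begin{aligned}P(N\in A)&\lesssim P(f(N+G)\le0)\lesssim P(f(N+G)\le-1)\\&\lesssim P(f(W+G)\le-1)\lesssim P(f(W)\le0).\end{aligned}$$

The first three inequalities follow from Lemma 2.1, Lemma 2.2 and (3.7), respectively. The last follows from Lemma 2.3 and (3.10), because $\Gamma\preceq\eta^2S^2$.

For the upper bound, let $\Omega_0$ be the event that $|\xi_i|\le1$ for all $i\in B$. By (3.4),

$$P(\Omega_0^c)\le\sum_{m\ge m_0}8\theta_m^{-8}e^{-1/(2\theta_m)}\le C\theta.$$

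Let $(\xi_i')$ have the law of $(\xi_i)$ given $\Omega_0$, independently of $W'$ and $N'$, and set $G'=\sum_{i\in B}\xi_i'x_i$. The $\xi_i'$ are independent, symmetric and bounded by one.

Given these variables, choose independent signs $\tilde\varepsilon_i$ with means $\xi_i'$. Unconditionally, the $\tilde\varepsilon_i$ are independent uniform signs. Thus $Y=W'+\sum_{i\in B}\tilde\varepsilon_ix_i$ has the law of $W$, and

$$E\big[(Y-W'-G')^{\otimes2}\mid W',\xi'\big]=\sum_{i\in B}(1-\xi_i'^2)x_i^{\otimes2}\preceq\eta^2S^2.$$

Lemma 2.3 and (3.10) give

$$P(W\in A)\lesssim P(f(W'+G')\le1).$$

Consider $\Delta(y)=P(f(W'+y)\le1)-P(f(N'+y)\le1)$. Since $|\Delta|\le5K\delta$,

$$|E\Delta(G')-E\Delta(G)|\le10K\delta\,P(\Omega_0^c).$$

Moreover, $|E\Delta(G)|$ is bounded by (3.7). This gives the first inequality in

$$\begin{aligned}P(f(W'+G')\le1)&\lesssim P(f(N'+G')\le1)\lesssim P(f(N')\le2)\\&\lesssim P(f(N')\le0)\lesssim P(N\in A).\end{aligned}$$

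The other three follow from Lemmas 2.3, 2.2 and 2.1, respectively; for Lemma 2.3, note that $\operatorname{Cov}G'\preceq\eta^2S^2$. The claim is proved.

STEP 4 (Conclusion). Fix an absolute value of $m_0\ge m_*$ for which $\theta^{-3}\ge64$ and the factor $C\theta^{1/3}$ in (3.3) is at most $1/2$. For a $\delta$-admissible family with $\delta\ge\delta_0$, take $b=\delta\theta^{-3}$. If $b\le1/4$, the claim applies. Otherwise, $d_c(W,N)\le1\le4b$. It follows that

$$K\le4\theta^{-3}+K/2.$$

Since $K$ is finite, it is bounded by an absolute constant, independently of $d$ and $\delta_0$.

We now apply the claim once more, with different parameters. If $\delta>1/256$, the proposition is trivial because of the term $\delta^2$. Otherwise, take $b=64\delta$, and let $m_0$ be the largest integer such that $a\le b8^{-m_0}$. If $m_0\ge m_*$, then (3.3) gives $d_c(W,N)\le C(a/\delta)^{1/9}\delta$. If $m_0<m_*$, then $a/\delta$ is bounded below, and the estimate $K\delta$ suffices. □

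3.3. *General summands.* Let $(X_i')$ be an independent copy of $(X_i)$, and put

$$M_i=\tfrac12(X_i+X_i'),\qquad Y_i=\tfrac12(X_i-X_i').$$

Then $\sum(M_i+\varepsilon_iY_i)$ has the law of $W$, and $\sum EM_i^{\otimes2}=\sum EY_i^{\otimes2}=\frac12\mathrm{Id}$.

PROOF OF THEOREM 3.1. Put $\rho=2(\delta_r(X)+\beta_r(X))$. We may assume that $\rho\le1/16$. The increasing function

$$\Psi(t)=\min\{t^4/\rho^2,\ t^3/\rho,\ t^2/\rho\}$$

satisfies $\sum E\Psi(|X_i|)\le1$. Define

$$\hat Y_i=Y_i\mathbf 1_{|Y_i|\le16\rho},\qquad\zeta_i=M_i+\varepsilon_i(Y_i-\hat Y_i),\qquad R=\sum_i\zeta_i,\qquad Q=\sum_i\hat Y_i^{\otimes2}.$$

Then $W$ has the law of $R+\sum\varepsilon_i'\hat Y_i$. The $\zeta_i$ are independent and centered, and $\operatorname{Cov}R=\mathrm{Id}-EQ$. Both $|Y_i|$ and $|\zeta_i|$ are at most $\max(|X_i|,|X_i'|)$, so

$$\sum_iE\Psi(|Y_i|)\le2,\qquad\sum_iE\Psi(|\zeta_i|)\le2.\tag{3.11}$$

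We have $t^2\le\Psi(t)/16$ for $t>16\rho$, and $t^4\le16\rho^2\Psi(t)$ for $t\le16\rho$. Therefore

$$EQ\succeq\tfrac38\mathrm{Id},\qquad E\|Q-EQ\|^2\le\sum_iE|\hat Y_i|^4\le32\rho^2.$$

In particular, $Q\succeq\frac14\mathrm{Id}$ outside an event of probability $O(\rho^2)$.

Condition on everything except the signs $\varepsilon_i'$. When $Q\succeq\frac14\mathrm{Id}$, apply Proposition 3.4 to the vectors $Q^{-1/2}\hat Y_i$, whose norms are at most $32\rho$. Then use Lemma 2.1 to replace $Q$ by $EQ$. Taking expectations, we find that for every convex Borel set $A$,

$$P(W\in A)=Eg(R)+O(\rho),\qquad g(x)=P(x+N_{EQ}\in A).$$

It remains to apply Lemma 2.5 with truncation level $\rho$. The required derivatives of $g$ are $O(1)$ by (2.2). By (3.11), $\delta_\rho(\zeta)^2\le2\rho^2$ and $\beta_\rho(\zeta)\le2\rho$. Also,

$$\sum_i(E|\zeta_i|^2)^2\le2\sum_iE\big[|\zeta_i|^4\mathbf 1_{|\zeta_i|\le1}\big]+2\Big(\sum_iE\big[|\zeta_i|^2\mathbf 1_{|\zeta_i|>1}\big]\Big)^2\le4\rho+8\rho^2.$$

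Integration over $s$ gives $Eg(R)=Eg(R_0)+O(\rho)=P(N\in A)+O(\rho)$. □

PROOF OF THEOREM 3.2. Since $\|\kappa\|\le\delta$, we may assume that $\delta\le1$. This time we do not truncate. Put

$$R=\sum_iM_i,\qquad Q=\sum_iY_i^{\otimes2},\qquad g(x)=P(x+N_{\mathrm{Id}/2}\in A).$$

Each of $\sum E|M_i|^4$, $\sum E|Y_i|^4$ and $E\|Q-EQ\|^2$ is at most $\delta^2$, and $E\max|Y_i|\le a$. Apply Proposition 3.4 conditionally as above, followed by Hölder's inequality and the second estimate of Lemma 2.1. We get

$$P(W\in A)=Eg(R)+\tfrac12E\langle\nabla^2g(R),Q-EQ\rangle+O(a+a^{1/9}\delta^{8/9}+\delta^2).\tag{3.12}$$

Let $\Lambda=E\nabla^3g(N_{\mathrm{Id}/2})$. By (2.1), $\langle\Lambda,\kappa\rangle=E[\mathbf 1_A(N)I_3(\kappa)]$. Apply Lemma 2.5, with $\zeta_i=M_i$ and $r=\infty$, to the functions $\langle\nabla^3g,\Theta\rangle$ with $\|\Theta\|=1$. This gives

$$\|E\nabla^3g(R_s)-\Lambda\|\le C\delta,\qquad0\le s\le1.\tag{3.13}$$

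Since $\sum EM_i^{\otimes3}=\kappa/4$, the same lemma applied to $g$ now yields

$$Eg(R)=P(N\in A)+\tfrac1{24}\langle\Lambda,\kappa\rangle+O(\delta^2).$$

For the second term of (3.12), write $Q-EQ=\sum(Y_i^{\otimes2}-EY_i^{\otimes2})$. In the $i$th term, expand $\nabla^2g(R)$ around $R-M_i$, which is independent of $(M_i,Y_i)$. The term of order zero has mean zero. Also, $EM_i=0$ and $E[Y_i^{\otimes2}\otimes M_i]=\frac14EX_i^{\otimes3}$. Hence

$$E\langle\nabla^2g(R),Q-EQ\rangle=\tfrac14\sum_i\langle E\nabla^3g(R-M_i),EX_i^{\otimes3}\rangle+O(\delta^2).$$

Replacing $R-M_i$ by $R$ costs at most $C\sum E|M_i|\,E|X_i|^3\le C\delta^2$. By (3.13), the last display therefore equals $\frac14\langle\Lambda,\kappa\rangle+O(\delta^2)$. Since $\frac1{24}+\frac18=\frac16$, we obtain (3.1). The remaining assertions follow by taking the supremum over $A$. □

**4. Exact asymptotics for multinomial vectors.** Throw $n$ balls independently and uniformly into $k=d+1$ cells. Let $n_j$ be the number of balls in cell $j$, and put

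$$W=\Big(\frac{n_j-n/k}{\sqrt{n/k}}\Big)_{1\le j\le k}.$$

This vector has identity covariance on the $d$-dimensional space $\{x:\sum x_j=0\}$. Let $N$ be standard Gaussian on that space. For $z\in\mathbb R$, consider the convex set

$$A_z=\Big\{x:\ \sum_j(e^{x_j}-\sqrt e)\le z\sqrt{k\,e(e-2)}\Big\}.$$

THEOREM 4.1. *We always have $d_c(W,N)\le Cd/\sqrt n$. There are absolute constants $c,d_0>0$ such that*

$$d_c(W,N)\ge c\,d/\sqrt n\qquad\text{whenever }d_0\le d\le c\sqrt n.$$

*Moreover, if $d\to\infty$ and $d=o(\sqrt n)$, then for every $z$,*

$$\frac{\sqrt n}d\big(P(W\in A_z)-P(N\in A_z)\big)\longrightarrow-\frac{e^{-z^2/2}}{6\sqrt{2\pi(e-2)}}.$$

PROOF. Let $u_j=e_j-k^{-1}(1,\dots,1)$, where $(e_j)$ is the canonical basis. The summands of $W$ are uniform on the vectors $\sqrt{k/n}\,u_j$. Thus

$$\delta=d/\sqrt n,\qquad a=\sqrt{d/n},\qquad\kappa=\sqrt{k/n}\sum_ju_j^{\otimes3}.$$

The upper bound follows from Theorem 3.1.

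Write $N_j=Z_j-\bar Z$, where the $Z_j$ are independent standard Gaussian variables and $\bar Z$ is their average. Since $\sum N_j=0$,

$$I_3(\kappa)=\frac k{\sqrt n}\,U_k,\qquad U_k=\frac1{\sqrt k}\sum_jN_j^3.$$

We have $EU_k^2\le6$, because $\|\kappa\|\le\delta$. Expanding in $\bar Z=O_P(k^{-1/2})$ gives

$$U_k=\frac1{\sqrt k}\sum_jH_3(Z_j)+o_P(1),$$

$$\frac1{\sqrt k}\sum_j(e^{N_j}-\sqrt e)=\frac1{\sqrt k}\sum_j(e^{Z_j}-\sqrt e-\sqrt e\,Z_j)+o_P(1).$$

These two variables converge jointly to a centered Gaussian pair. The second limit has variance $e(e-2)$, and the covariance is $E[e^{Z_1}H_3(Z_1)]=\sqrt e$. By uniform integrability,

$$E[\mathbf 1_{A_z}(N)U_k]\longrightarrow-\frac{e^{-z^2/2}}{\sqrt{2\pi(e-2)}}\qquad(k\to\infty).$$

Finally, the right-hand side of (3.1), divided by $\delta$, is at most $C(d^{-1/18}+d/\sqrt n)$. This proves the stated limit, and the lower bound follows by taking $z=0$. □

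In particular, the convex distance does not tend to zero when $d$ is a small fixed multiple of $\sqrt n$. The condition $d=o(\sqrt n)$ is therefore sharp even for summands of constant length.

**5. Convex functionals of Gaussian fields.** Because its constant is absolute, Theorem 3.1 passes to infinite dimension. Let $\mathfrak H$ be a real separable Hilbert space, and let $Z=\{Z(h):h\in\mathfrak H\}$ be an isonormal Gaussian process. Let $(\xi_i)_{i\ge1}$ be independent centered $\mathfrak H$-valued random elements such that

$$\sum_iE\langle\xi_i,h\rangle_{\mathfrak H}^2=\|h\|_{\mathfrak H}^2,\qquad h\in\mathfrak H.$$

The series $W(h)=\sum_i\langle\xi_i,h\rangle_{\mathfrak H}$ converges in $L^2$ and defines a field with the covariance of $Z$. Consider a functional

$$F(w)=\sup_{m\ge1}\phi_m\big(w(h_1),\dots,w(h_m)\big),$$

where $h_j\in\mathfrak H$ and each $\phi_m:\mathbb R^m\to\mathbb R$ is convex. The supremum of the field over any countable index set is an example.

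THEOREM 5.1. *For every such $F$,*

$$\sup_{z\in\mathbb R}|P(F(W)\le z)-P(F(Z)\le z)|\le C\min\Big\{\sum_iE\|\xi_i\|_{\mathfrak H}^3,\ \Big(\sum_iE\|\xi_i\|_{\mathfrak H}^4\Big)^{1/2}\Big\}.$$

PROOF. First restrict the supremum defining $F$ to $m\le M$, and project the $\xi_i$ onto the span of $h_1,\dots,h_M$. Projection does not increase norms, and the covariance of the $n$th partial sum tends to the identity on this span. Apply Theorem 3.1 to the normalized partial sums, and let $n\to\infty$ using (2.3). The sublevel sets of the restricted functional are convex, so the required bound holds for it. As $M\to\infty$, the corresponding events decrease to $\{F\le z\}$. □

The bound involves neither the metric entropy of the index set nor any estimate on the density of $F(Z)$.
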